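\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Op}{\mathcal{O}\mathfrak{p}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hol}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{C})}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diag}{diag}

\title[Generic injectivity of the holonomy map for opers]{Generic injectivity of the holonomy map and simultaneous uniformization for opers}
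\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be a complex simple Lie group of adjoint type. Sanders proved that the holonomy map on the moduli space of marked $\G$-opers is an immersion. We prove that in rank at least two it is generically injective: on every Riemann surface, a very general oper shares its holonomy with no other marked oper. For every $\G$, we prove that the oper loci of two oppositely oriented surfaces meet in an infinite discrete set. This gives the discreteness of real opers in all types. Finally, we show that for surfaces of the same orientation the intersection can have positive dimension, already for $\PSL$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$. By the theorem of Hejhal, Earle and Hubbard, a complex projective structure on $\Sigma$ is locally determined by its holonomy. It is not globally determined, since grafting changes a Fuchsian structure without changing its holonomy \cite{Gol87}.

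For a complex simple Lie group $\G$ of adjoint type and rank $\ell$, the role of projective structures is played by the $\G$-opers of Beilinson and Drinfeld \cite{BD05}. Sanders \cite{San18} constructed the moduli space $\Op_\Sigma$ of marked $\G$-opers as a bundle over Teichm\"uller space $\T_\Sigma$. His main theorem states that the holonomy map
\[
\Hol:\Op_\Sigma\to\cF
\]
to the moduli space of irreducible flat $\G$-bundles without automorphisms is a holomorphic immersion. The restriction of $\Hol$ to the fiber $\Op_X$ over $X\in\T_\Sigma$ is injective, and we denote its image by $\cL_X$. Because of grafting, $\Hol$ itself is never injective. These facts, recorded in \cite{Lem26}, appear to be all that is known about its fibers in higher rank.

Our first theorem passes from local to global injectivity. Write $\overline\Sigma$ for the oppositely oriented surface and $\Op^\pm=\Op_\Sigma\sqcup\Op_{\overline\Sigma}$.

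\begin{theorem}\label{A}
Suppose $\ell\geq2$ and let $X\in\T_\Sigma$ be arbitrary. There is a countable union of nowhere dense, locally closed analytic subsets of $\Op_X$ outside which every oper is the only point of $\Op^\pm$ with its holonomy. In particular, $\Hol$ is injective on a residual subset of $\Op_\Sigma$ of full measure.
\end{theorem}

Thus the holonomy of a very general oper determines the orientation, the marked Riemann surface and the oper. The hypothesis on $\ell$ is necessary: for $\PSL$, every structure close to a Fuchsian one shares its holonomy with a structure close to a grafted one.

Next we describe the coincidences between opposite orientations. Let $\cP^-\subset\Op_\Sigma\times\Op_{\overline\Sigma}$ be the analytic set of pairs with equal holonomy, and let
\[
\Psi:\cP^-\to\T_\Sigma\times\T_{\overline\Sigma}
\]
be the projection. Its fiber over $(X,Y)$ is $\cL_X\cap\cL_Y$. For $\PSL$, Bers' simultaneous uniformization theorem \cite{Ber60} says that $\Psi$ is bijective on the quasi-Fuchsian component.

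\begin{theorem}\label{B}
For every $\G$ the following hold.
\begin{enumerate}
\item Every fiber of $\Psi$ is discrete and infinite.
\item The space $\cP^-$ has pure dimension $6g-6$, and $\Psi$ is open and locally a finite branched covering.
\item Every piecewise real-analytic path in $\T_\Sigma\times\T_{\overline\Sigma}$ lifts to $\cP^-$, with any prescribed lift of its initial point. Hence $\Psi$ is surjective on every connected component.
\end{enumerate}
\end{theorem}

For $\PSL$ this is due to Baba \cite{Bab23,Bab25}, by different methods. The case $Y=\overline X$ gives the following.

\begin{corollary}\label{real}
For every $\G$, every $X$ and every real form of $\G$, the opers on $X$ whose holonomy is conjugate into that real form make up a closed discrete subset of $\Op_X$.
\end{corollary}

The discreteness of real opers was conjectured by Etingof, Frenkel and Kazhdan \cite[Conjecture 1.11(1)]{EFK23}. Faltings \cite{Fal83} had proved it in rank one. Dimakis and Wentworth \cite{DW26} recently proved it for $\mathrm{SL}_n$, together with transversality. Their result also covers types $B$, $C$ and $G_2$, whose opers are special $\mathrm{SL}_n$-opers. They report a forthcoming proof of discreteness by Etingof, Frenkel and Kazhdan, which we have not seen.

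Two stronger statements suggest themselves. One is that $\cL_X\cap\cL_Y$ is discrete whenever $X\ne Y$. The other is that, for $\ell\geq2$, the map $\Hol$ is injective on opers with Zariski dense holonomy. Both are false.

\begin{theorem}\label{C}
\begin{enumerate}
\item For every $\G$ there are distinct $X,Y\in\T_\Sigma$ such that $\cL_X\cap\cL_Y$ has complex dimension at least $\ell(g+1)$ if $g\geq3$, and at least $\ell$ if $g=2$.
\item Suppose $\ell\geq2$ and $\G$ has type $A_2$, $B_\ell$ with $\ell\neq3$, $C_\ell$, $G_2$, $F_4$, $E_7$ or $E_8$. Then there are two distinct points of $\Op_\Sigma$ with the same Zariski dense holonomy.
\end{enumerate}
\end{theorem}

For $\PSL$, part (1) contradicts the discreteness asserted in \cite{Bab23}, and restated in \cite{Bab25}, in the case where $X$ and $Y$ have the same orientation. Our example is a short dimension count, independent of the analysis in this paper. We use no result from those two articles.

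The main tool for Theorems \ref{A} and \ref{B} is a function $W$ of two opers with equal holonomy. It is a Chern--Simons functional, modelled on the renormalized volume of a quasi-Fuchsian manifold \cite{KS08}. We show that $W$ is locally constant when both Riemann surfaces are fixed. We also show that it is asymptotic to the sum of the areas of the two spectral curves if the orientations are opposite, and to their difference if they agree. In the first case $W$ is proper, which forces discreteness. In the second, a large family of coincidences produces an isometry between spaces of pluricanonical forms.

We do not determine the dimension of the exceptional set in Theorem \ref{A}, or whether $\Psi$ actually ramifies.

\subsection{Conventions}
Endomorphisms carry the Hilbert--Schmidt norm, and eigenvalues are counted with multiplicity. Put $\T^\pm=\T_\Sigma\sqcup\T_{\overline\Sigma}$, with any Riemannian metric. We set $\epsilon_X=1$ for $X\in\T_\Sigma$ and $\epsilon_X=-1$ for $X\in\T_{\overline\Sigma}$. A dot denotes the derivative along a path. Standard facts about analytic sets are taken from \cite{GR84}.

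\subsection{Roadmap}
Section \ref{gauge} proves a volume estimate for arbitrary flat bundles. Section \ref{models} recalls the explicit models of opers. Section \ref{volume} constructs $W$ and finds its asymptotics. Theorem \ref{B} and its corollary are proved in Section \ref{opposite}, and Theorems \ref{A} and \ref{C} in Section \ref{holonomy}.

\section{Gauge theory preliminaries}\label{gauge}

\subsection{The volume between two metrics}
Let $(V,D)$ be a flat complex vector bundle of rank $n$. A Hermitian metric $h$ splits $D=A+\psi$ into a unitary connection and a self-adjoint $1$-form. In a parallel frame, $\psi=-\frac12h^{-1}dh$. Flatness reads
\begin{equation}\label{flat}
F_A+\psi\wedge\psi=0,\qquad d_A\psi=0.
\end{equation}
Given metrics $h_0,h_1$ on a flat bundle over $\Sigma$, join them by a metric on the pullback to $[0,1]\times\Sigma$ and define the real number
\[
\Vol(h_0,h_1)=-\frac{4i}{3}\int_{[0,1]\times\Sigma}\tr(\psi\wedge\psi\wedge\psi).
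\]
The form $\tr(h^{-1}dh)^3$ is closed and the metrics form a convex set. Hence $\Vol$ does not depend on the interpolation, and
\begin{equation}\label{cocycle}
\Vol(h_0,h_2)=\Vol(h_0,h_1)+\Vol(h_1,h_2).
\end{equation}

Consider a smooth path of flat connections and metrics over $\Sigma$. Apply a path of gauge transformations which makes the metric $h$ constant, and put
\[
\theta(h)=2i\int_\Sigma\tr(\dot A\wedge\psi).
\]
Up to conjugation, another choice of gauge changes $\dot A$ by a $d_A$-exact form. Since $d_A\psi=0$, the number $\theta(h)$ is well defined.

\begin{lemma}\label{variation}
Along a smooth path of triples $(D,h_0,h_1)$, the derivative of $\Vol(h_0,h_1)$ is $\theta(h_1)-\theta(h_0)$.
\end{lemma}

\begin{proof}
Work on $[0,1]\times\Sigma$, in a gauge where the metric is constant along the path. By \eqref{flat}, $d_A\dot A=-\dot\psi\wedge\psi-\psi\wedge\dot\psi$. Therefore
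\[
d\tr(\dot A\wedge\psi)=-2\tr(\dot\psi\wedge\psi\wedge\psi)=-\tfrac23\,\tfrac{d}{dt}\tr(\psi\wedge\psi\wedge\psi).
\]
Now apply Stokes' theorem.
\end{proof}

\subsection{The volume estimate}
Fix a Riemannian metric on $\Sigma$, and call $\tau=d_A^*\psi$ the tension of $h$. The following bound does not involve the distance between the two metrics. The second step of its proof is a variant of Donaldson's subharmonicity argument \cite{Don85}.

\begin{proposition}\label{estimate}
There is a constant $C$, depending only on $n$, such that
\[
|\Vol(h_0,h_1)|\leq C\big(\|\psi_0\|_{L^2}+\|\psi_1\|_{L^2}\big)\big(\|\tau_0\|_{L^1}+\|\tau_1\|_{L^1}\big)^{1/2},
\]
where $\psi_j$ and $\tau_j$ are defined and measured using $h_j$.
\end{proposition}

\begin{proof}
Near a given point, choose a parallel frame in which $h_0=I$ and $h_1=\diag(e^{\lambda_i})$ at that point. There, put $P=dh_0$ and $Q=h_1^{-1/2}dh_1\,h_1^{-1/2}$. These are Hermitian matrices of $1$-forms with $|P|=2|\psi_0|$ and $|Q|=2|\psi_1|$. The quantity
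\[
S=\sum_{i,j}\tanh^2\Big(\frac{\lambda_i-\lambda_j}{2}\Big)\big(|P_{ij}|^2+|Q_{ij}|^2\big)
\]
is independent of the frame and is a continuous function on $\Sigma$.

For $t\in\mathbb R$ set $h=h_0+e^th_1$, $x_i=(1+e^{t+\lambda_i})^{-1}$ and $y_i=1-x_i$. At the given point $h^{-1}\partial_th=\diag(y_i)$, and $B=h^{-1/2}(d_\Sigma h)h^{-1/2}$ has entries
\[
B_{ij}=\sqrt{x_ix_j}\,P_{ij}+\sqrt{y_iy_j}\,Q_{ij}.
\]

\emph{Step 1: $S$ controls the volume.} The metrics $h/(1+e^t)$ run through the segment from $h_0$ to $h_1$. The scalar factor does not affect the $3$-form, which is
\[
\tr(h^{-1}dh)^3=\tfrac32\,dt\wedge\sum_{i,j}(y_i-y_j)B_{ij}\wedge B_{ji}.
\]
If $\lambda=\lambda_i-\lambda_j\geq0$, then $y_i-y_j=(1-e^{-\lambda})y_ix_j$. Since $\int_{\mathbb R}x_iy_i\,dt=1$ for all $i$, both $\int(y_i-y_j)x_ix_j\,dt$ and $\int(y_i-y_j)y_iy_j\,dt$ are at most $1-e^{-\lambda}\leq2\tanh(\lambda/2)$. Moreover $|B_{ij}|^2\leq2x_ix_j|P_{ij}|^2+2y_iy_j|Q_{ij}|^2$. Integrating in $t$ and using the Cauchy--Schwarz inequality, we obtain
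\begin{equation}\label{step1}
|\Vol(h_0,h_1)|\leq C\big(\|\psi_0\|_{L^2}+\|\psi_1\|_{L^2}\big)\Big(\int_\Sigma S\Big)^{1/2}.
\end{equation}

\emph{Step 2: the tension controls $S$.} Take $t=0$. At the center of normal coordinates, with $\Delta=\partial_1^2+\partial_2^2$, the definition of the tension gives
\[
\Delta h_j=\sum_a(\partial_ah_j)h_j^{-1}(\partial_ah_j)+2h_j\tau_j .
\]
Since $\Delta\log\det h=\tr(h^{-1}\Delta h)-|B|^2$, it follows that
\[
\Delta\log\det h\geq\sum_{i,j}\Big(\frac{x_i+x_j}{2}|P_{ij}|^2+\frac{y_i+y_j}{2}|Q_{ij}|^2-|B_{ij}|^2\Big)-C(|\tau_0|+|\tau_1|).
\]
Because $\sqrt{x_ix_j}+\sqrt{y_iy_j}\leq1$, we have $|B_{ij}|^2\leq\sqrt{x_ix_j}|P_{ij}|^2+\sqrt{y_iy_j}|Q_{ij}|^2$. Both $(\sqrt{x_i}-\sqrt{x_j})^2$ and $(\sqrt{y_i}-\sqrt{y_j})^2$ are at least $(x_i-x_j)^2/4$. Thus
\begin{equation}\label{subharmonic}
\Delta\log\det h\geq\frac18\sum_{i,j}(x_i-x_j)^2\big(|P_{ij}|^2+|Q_{ij}|^2\big)-C(|\tau_0|+|\tau_1|).
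\end{equation}

Apply \eqref{subharmonic} to $\mathrm{End}(V)$ with the two induced metrics. Its flat transition matrices have determinant one, so $\log\det h$ becomes a global function $u$. The matrices $P,Q,\tau_j$ are replaced by $\ad P,\ad Q,\ad\tau_j$. In the frame of elementary matrices $E_{ij}$, the number $x$ attached to $E_{ij}$ is $(1+e^{\lambda_i-\lambda_j})^{-1}$, and the one attached to $E_{jj}$ is $\frac12$. For $i\neq j$, the entries of $\ad P$ and $\ad Q$ from $E_{jj}$ to $E_{ij}$ are $P_{ij}$ and $Q_{ij}$. Keeping only these terms gives
\[
\Delta u\geq\tfrac1{32}S-C(|\tau_0|+|\tau_1|).
\]
Integrate over $\Sigma$ and substitute in \eqref{step1}.
\end{proof}

\section{$\G$-opers and explicit models}\label{models}

\subsection{Lie theory preliminaries}
Fix a principal subalgebra $\mathfrak s\simeq\mathfrak{sl}_2(\C)$ of $\g$. Let $\g=\bigoplus_j\g_j$ be the associated height grading, and let $e\in\g_1$, $f\in\g_{-1}$ be the nilpotent generators of $\mathfrak s$. As an $\mathfrak s$-module, $\g$ is a sum of irreducibles $U_1=\mathfrak s,U_2,\dots,U_\ell$, with highest weight vectors $e_i\in\g_{d_i-1}$ and $e_1=e$. Here $2=d_1\leq\dots\leq d_\ell$, and $d_i<d_\ell$ for $i<\ell$. By Kostant's theorem \cite{Kos63}, $f+\sum c_ie_i$ is nilpotent only when all $c_i$ vanish.

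\subsection{The models}
A $\G$-oper on $X$ consists of a representation $\rho:\pi_1(\Sigma)\to\G$ and a $\rho$-equivariant holomorphic developing map from $\widetilde X$ to the flag variety. The derivative of this map is required to lie everywhere in the open orbit of the Borel subgroup on $(\g_{-1}+\mathfrak b)/\mathfrak b$, where $\mathfrak b=\bigoplus_{j\geq0}\g_j$. Projective structures induce $\G$-opers through $\mathfrak s$.

Let $K$ be the canonical bundle of $X$ and put
\[
V=\bigoplus_jK^j\otimes\g_j,\qquad\cB_X=\bigoplus_{i=1}^\ell H^0(X,K^{d_i}),\qquad N=\dim\cB_X=(g-1)\dim\G.
\]
For $q\in\cB_X$, we view $\varphi_q=\ad(f+\sum q_ie_i)$ as an $\mathrm{End}(V)$-valued $(1,0)$-form. The model in \cite[Section 4]{San18} is the flat connection
\begin{equation}\label{model}
D_q=\nabla+\varphi_q+\nu .
\end{equation}
Here $\nabla$ is induced by the Chern connection of the hyperbolic metric, and the $(0,1)$-form $\nu$ is the suitably normalized hyperbolic metric tensored with $\ad e$. We use the following known results.

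\begin{theorem}[\cite{BD05,Gol84,San18}]\label{known}
\begin{enumerate}
\item The space $\cF$ is a complex manifold of dimension $2N$, with symplectic form $\eta(\alpha,\alpha')=\int_\Sigma\tr(\alpha\wedge\alpha')$. The holonomy of every oper lies in $\cF$.
\item The map $(X,q)\mapsto D_q$ is a diffeomorphism from the vector bundle with fibers $\cB_X$ onto $\Op_\Sigma$, and it is biholomorphic on each fiber.
\item The map $\Hol$ is a holomorphic immersion, and it embeds each $\Op_X$ as a closed Lagrangian submanifold $\cL_X$.
\end{enumerate}
\end{theorem}

A direct proof of injectivity on $\Op_X$ is given in \cite[Theorem 3.8]{Lem26}. From now on we write opers as pairs $(X,q)$.

Represent the points of $\T^\pm$ by a smooth family of complex structures on $\Sigma$. Over each component of $\T^\pm$, identify the bundles $K$ smoothly and unitarily with one fixed line bundle. Then $V$ is a fixed graded bundle of Lie algebras. A Hermitian product on $\g$ for which the $\g_j$ are orthogonal gives a fixed metric $k$ on $V$. For a suitable product, this is the Epstein--Poincar\'e surface of \cite{Lem26}.

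\subsection{Scaling and spectral area}
For $r\in\C^*$ put $r\cdot q=(r^{d_i}q_i)_i$. Let $|q|=\max_i\|q_i\|_\infty^{1/d_i}$, using the hyperbolic metric. If $\zeta_r$ acts on $K^j\otimes\g_j$ by $r^{-j}$, then
\begin{equation}\label{scaled}
\zeta_rD_q\zeta_r^{-1}=\nabla+r\varphi_{r^{-1}\cdot q}+r^{-1}\nu .
\end{equation}
For a metric $h$ on $V$ we write $h^r=\zeta_r^*h$. So $D_q$ with the metric $h^r$ is isomorphic to \eqref{scaled} with the metric $h$.

In a coordinate $z=x+iy$, write $\varphi_q=M\,dz$ and let $\lambda_j$ be the eigenvalues of $M$. The \emph{spectral area} of $q$ is
\[
\cA(q)=\int_X\sum_j|\lambda_j|^2\,dx\,dy .
\]
It is continuous, it satisfies $\cA(r\cdot q)=|r|^2\cA(q)$, and by Kostant's theorem it vanishes only at $q=0$. Hence, for $X$ in a compact set,
\begin{equation}\label{comparable}
C^{-1}|q|^2\leq\cA(q)\leq C|q|^2 .
\end{equation}

\begin{lemma}\label{normal}
Given $q\in\cB_X$ and $\delta>0$, there is a smooth metric $h$ on $V$ such that
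\[
\cA(q)\leq\int_X|M|_h^2\,dx\,dy\leq\cA(q)+\delta,\qquad
\int_X\big|[M,M^*]\big|_h\,dx\,dy\leq4\sqrt{\delta(\cA(q)+\delta)} .
\]
\end{lemma}

\begin{proof}
In a suitable unitary basis, $M$ is the sum of a diagonal matrix and a strictly triangular matrix $M'$. Then $|M|^2=\sum|\lambda_j|^2+|M'|^2$ and $|[M,M^*]|\leq4|M||M'|$. It therefore suffices to arrange the upper bound on $\int|M|_h^2$.

At a single point, rescaling a triangularizing basis makes $|M'|$ as small as we like. By continuity and compactness, there are a finite triangulation of $X$ and global smooth metrics $h_a$, one for each triangle, with the following property. The discontinuous metric which equals $h_a$ on the $a$-th triangle gives an integral at most $\cA(q)+\delta/2$. Approximate the indicator functions of the triangles almost everywhere by smooth partitions of unity $\chi_a$, and take $h=\sum\chi_ah_a$. These metrics are uniformly equivalent, so dominated convergence finishes the proof.
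\end{proof}

\textbf{Remark:} No condition on the spectral curve is needed. It may be singular or non-reduced.

\section{The volume of a pair of opers}\label{volume}

Let $\cP\subset\Op^\pm\times\Op^\pm$ be the closed analytic set of pairs $p=(X,q;Y,q')$ with equal holonomy, and again write $\Psi(p)=(X,Y)$. Put $R(p)=\max(1,|q|,|q'|)$.

The two flat $\G$-bundles of $p$ are related by a unique isomorphism, which we use to identify their adjoint bundles. This isomorphism is continuous in $p$ and smooth along smooth families, because the representations lying over $\cF$ form a principal $\G$-bundle.

For an oper on $X$ and a metric $h$, let $E(h)=\int_X|\psi|^2$ be the energy, computed in the conformal class of $X$. Given metrics $h_0,h_1$ on the bundles of the two opers, put
\[
W(p;h_0,h_1)=\epsilon_XE(h_0)-\epsilon_YE(h_1)+\Vol(h_0,h_1).
\]
Let $W(p)$ be its value when each oper carries its metric $k$. This is a continuous function on $\cP$.

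\begin{theorem}\label{W}
Let $\cK\subset\T^\pm\times\T^\pm$ be compact.
\begin{enumerate}
\item There is a constant $C$ such that $|\dot W|\leq CR^2(|\dot X|+|\dot Y|)$ along every smooth path in $\Psi^{-1}(\cK)$. In particular, $W$ is constant on each connected component of each fiber of $\Psi$.
\item As $R\to\infty$ in $\Psi^{-1}(\cK)$,
\[
W(p)=\epsilon_X\cA(q)-\epsilon_Y\cA(q')+o(R^2).
\]
\end{enumerate}
\end{theorem}

The proof of (2) rests on the fact that a large oper carries a nearly harmonic metric. For $\PSL$, this phenomenon is studied in \cite{Dum17,OSWW20}.

We begin with a single oper. Along a path $(X,q,r)$ with $r\geq1$, and for a fixed metric $h$ on $V$, set
\[
\xi(h^r)=\epsilon_X\tfrac{d}{dt}E(h^r)-\theta(h^r).
\]

\begin{lemma}\label{defect}
If $X$ and $r$ are constant, then $\xi(h^r)=0$. In general, at any time when $r\geq|q|$,
\[
|\xi(h^r)|\leq C\big(r^2|\dot X|+|\dot r|/r\big),
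\]
where $C$ depends only on $h$ and on a compact set containing $X$.
\end{lemma}

\begin{proof}
Let $D$ be the connection \eqref{scaled}, with the constant metric $h$, and let $\beta$ be the $(0,1)$-part of $\dot D$. The Hodge star of $X$ acts by $-i$ on $(1,0)$-forms and by $i$ on $(0,1)$-forms. Hence $i\dot A=-{*\dot\psi}+i(\beta-\beta^*)$, and
\[
\theta=2\epsilon_X\int_X\langle\psi,\dot\psi\rangle+2i\int_\Sigma\tr\big((\beta-\beta^*)\wedge\psi\big).
\]
On the other hand, $\dot E=2\int_X\langle\psi,\dot\psi\rangle+O(|\dot X|E)$. Therefore
\[
|\xi|\leq C\big(\|\beta\|_{L^2}\|\psi\|_{L^2}+|\dot X|\,\|\psi\|_{L^2}^2\big).
\]
If $X$ and $r$ are constant, then $\beta=0$, which proves the first claim.

If $r\geq|q|$, then $\psi$ and $\phi=r\varphi_{r^{-1}\cdot q}$ are $O(r)$. Let $\Pi$ be the projection onto $(0,1)$-forms. Differentiating $\Pi\phi=0$ gives $\Pi\dot\phi=-\dot\Pi\phi=O(r|\dot X|)$. The other two terms of \eqref{scaled} contribute $O(|\dot X|+|\dot r|/r^2)$ to $\beta$. The second claim follows.
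\end{proof}

\begin{proof}[Proof of Theorem \ref{W}]
For a single oper define
\[
\cM_h=\epsilon_XE(h^r)-\epsilon_XE(k)-\Vol(k,h^r).
\]
This plays the part of Donaldson's functional \cite{Don85}. By Lemma \ref{variation}, its derivative along a path is $\xi(h^r)-\xi(k)$. So Lemma \ref{defect} shows that $\cM_h=\cM_h(X,r)$ does not depend on $q$. We may thus estimate it at $q=0$, where the same lemma gives, for $r\geq1$ and $X$ in a compact set,
\begin{equation}\label{M}
|\cM_h(X,r)|\leq C_h(1+\log r),\qquad|d_X\cM_h(X,r)|\leq C_hr^2 .
\end{equation}
By \eqref{cocycle},
\begin{equation}\label{change}
W(p)=W(p;h_0^r,h_1^r)-\cM_{h_0}(X,r)+\cM_{h_1}(Y,r).
\end{equation}

To prove (1) at a given time, take $h_0$ and $h_1$ to be the metrics $k$, and freeze $r$ at the value of $R$ at that time. By Lemma \ref{variation}, the first term on the right of \eqref{change} has derivative $\xi(h_0^r)-\xi(h_1^r)$. Lemma \ref{defect} and \eqref{M} now give the inequality. It shows that $W$ is locally constant on the regular part of a fiber. By continuity, $W$ is constant on each irreducible component, and hence on each connected component.

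To prove (2), consider a sequence $p_n$ with $R_n\to\infty$. After passing to a subsequence,
\[
X_n\to X,\qquad Y_n\to Y,\qquad R_n^{-1}\cdot q_n\to a\in\cB_X,\qquad R_n^{-1}\cdot q_n'\to b\in\cB_Y.
\]
We must show that $R_n^{-2}W(p_n)\to\epsilon_X\cA(a)-\epsilon_Y\cA(b)$. Fix $0<\delta<1$, and let $h_0,h_1$ be given by Lemma \ref{normal} for $a,b$. Apply \eqref{change} with $r=R_n$. By \eqref{M}, the last two terms are $o(R_n^2)$.

Put $\varphi_n=\varphi_{R_n^{-1}\cdot q_n}$, which converges smoothly to $\varphi_a$. In the gauge \eqref{scaled}, the first oper has
\[
\psi=\tfrac12R_n(\varphi_n+\varphi_n^*)+O(1),\qquad A=A^0+\tfrac12R_n(\varphi_n-\varphi_n^*)+O(1).
\]
Here $A^0$ is a fixed unitary connection, and the errors are bounded in $C^1$ for fixed $\delta$. Let $v_1,v_2$ be an orthonormal frame for the background metric of Proposition \ref{estimate}. Then
\[
\tau=-\tfrac12R_n^2\sum_{j=1}^2[\varphi_n(v_j),\varphi_n(v_j)^*]+O(R_n).
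\]
By Lemma \ref{normal},
\[
\lim R_n^{-2}E(h_0^{R_n})\in[\cA(a),\cA(a)+\delta],\qquad\limsup R_n^{-2}\|\tau\|_{L^1}\leq C\delta^{1/2},
\]
with $C$ independent of $\delta$. The same holds for the second oper. Proposition \ref{estimate} then gives
\[
\limsup R_n^{-2}\big|\Vol(h_0^{R_n},h_1^{R_n})\big|\leq C\delta^{1/4}.
\]
Since $W(p_n)$ does not depend on $\delta$, letting $\delta\to0$ proves (2).
\end{proof}

\section{Simultaneous uniformization and real opers}\label{opposite}

\begin{proof}[Proof of Theorem \ref{B}]
On $\cP^-$ the two areas in Theorem \ref{W} have the same sign. So by \eqref{comparable}, over each compact subset of $\T_\Sigma\times\T_{\overline\Sigma}$ there are constants with
\begin{equation}\label{proper}
C^{-1}R^2\leq W+C_0\leq CR^2 .
\end{equation}
Since $W$ is constant on a connected component of a fiber, that component is bounded. It is therefore a compact connected analytic subset of $\cB_X\times\cB_Y\simeq\C^{2N}$, hence a point. Thus the fibers are discrete.

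The set $\cP^-$ is locally defined by $2N$ equations in a manifold of dimension $2N+6g-6$. Each of its irreducible components therefore has dimension at least $6g-6$. Discreteness of the fibers forces equality. A holomorphic map with discrete fibers from a pure-dimensional analytic space to a manifold of the same dimension is open and is locally a finite branched covering. This proves (2).

For (3), it suffices to treat a real-analytic path $c$ on $[0,1]$. Extend $c$ holomorphically to a neighborhood $\Omega\subset\C$ of $[0,1]$. By (2), the space
\[
\{(z,p)\in\Omega\times\cP^-:c(z)=\Psi(p)\}
\]
has pure dimension one. Its normalization $\Gamma$ is a Riemann surface, and the projection $\Gamma\to\Omega$ is non-constant on every component. Hence the interval lifts locally from any point, and lifts are smooth away from a locally finite set of times.

Take a lift defined on $[0,t_*)$. Theorem \ref{W}(1) and \eqref{proper} bound the derivative of $\log(W+C_0)$ along it. Consequently
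\begin{equation}\label{gronwall}
C_c^{-1}R(0)\leq R(t)\leq C_cR(0),
\end{equation}
where $C_c$ depends only on $c$. The lift thus stays in a compact subset of $\Gamma$. Its limit set as $t\to t_*$ is connected and lies in a discrete fiber, so the lift converges and can be continued. This proves (3).

It remains to see that the fibers are infinite. By Tanigawa's theorem \cite{Tan97}, every $X$ carries infinitely many projective structures with Fuchsian holonomy. Conjugating their developing maps gives structures on $\overline X$ with the same holonomy. The induced $\G$-opers show that the fiber over $(X,\overline X)$ is infinite. As this fiber is closed and discrete, $R$ is unbounded on it. Join $(X,\overline X)$ to $(X,Y)$ by a piecewise real-analytic path. By (3) and \eqref{gronwall}, $R$ is also unbounded on the fiber over $(X,Y)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{real}]
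Let $c$ be the antiholomorphic involution defining the real form. It acts antiholomorphically on the variety of Borel subalgebras and preserves the open orbits in the definition of an oper. Composing developing maps with $c$ therefore gives a homeomorphism $\Xi\mapsto\Xi^c$ from $\Op_X$ to $\Op_{\overline X}$, which replaces the holonomy $\rho$ by $c\circ\rho$. If $\rho$ is conjugate into the real form, then $(\Xi,\Xi^c)$ belongs to the closed discrete set $\Psi^{-1}(X,\overline X)$.
\end{proof}

\section{The holonomy map}\label{holonomy}

\subsection{Recovering the Riemann surface}
Throughout this subsection, $X,Y\in\T_\Sigma$. Let $\Lambda\subset\cB_X$ be an affine subspace. We say that $\Lambda$ is \emph{shared with} $Y$ if there is a holomorphic map $\Phi$ from a non-empty connected open subset of $\Lambda$ to $\cB_Y$ such that $\Hol(Y,\Phi(q))=\Hol(X,q)$.

\begin{lemma}\label{continuation}
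In this situation $\Phi$ extends holomorphically to all of $\Lambda$ with the same property, and $\cA(\Phi(q))/\cA(q)\to1$ as $q\to\infty$ in $\Lambda$.
\end{lemma}

\begin{proof}
Let $Z$ be the connected component of $\Psi^{-1}(X,Y)$ containing the graph of $\Phi$. The function $W$ is constant on $Z$. By Theorem \ref{W}(2) and \eqref{comparable}, $\cA(q')/\cA(q)\to1$ as $(q,q')\to\infty$ in $Z$. In particular the projection $Z\to\cB_X$ is proper. It is injective because $\Hol$ is injective on $\Op_Y$. By Remmert's theorem its image is a closed analytic set, and so the image contains $\Lambda$. The inverse over $\Lambda$ is continuous, and it is holomorphic because $\Hol$ is an immersion.
\end{proof}

We first recover the unmarked surface from the differentials of top degree. The use of Rudin's theorem follows Markovic's proof of Royden's theorem \cite{Mar03}.

\begin{proposition}\label{unmarked}
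Suppose $\ell\geq2$ and put $d=d_\ell$. If some subspace $q+H^0(X,K^d)$ is shared with $Y$, then $X$ and $Y$ are isomorphic as unmarked Riemann surfaces.
\end{proposition}

\begin{proof}
By Lemma \ref{continuation} and \eqref{comparable}, the $i$-th component of $\Phi(q+s)$ is an entire function of $s$ of growth $O(\|s\|^{d_i/d})$. By Liouville's theorem it is constant for $i<\ell$ and affine for $i=\ell$. Thus $\Phi(q+s)=\Phi(q)+Ts$ for a linear map $T:H^0(X,K^d)\to H^0(Y,K^d)$.

By homogeneity, $\cA(0,\dots,0,s)=c_\g\int|s|^{2/d}$ for a constant $c_\g>0$. Replace $s$ by $r^ds$ in Lemma \ref{continuation} and let $r\to\infty$. This gives
\[
\int_Y|Ts|^{2/d}=\int_X|s|^{2/d}.
\]
So $T$ is injective, and hence bijective.

Rudin's theorem \cite{Rud76} states the following. Let $\mu,\mu'$ be finite positive measures, and let $p>0$ not be an even integer. Suppose $u_j\in L^p(\mu)$ and $u_j'\in L^p(\mu')$ satisfy
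\[
\int\Big|1+\sum_{j=1}^mz_ju_j\Big|^pd\mu=\int\Big|1+\sum_{j=1}^mz_ju_j'\Big|^pd\mu'\qquad\text{for all }z\in\C^m.
\]
Then the measures $u_*\mu$ and $u'_*\mu'$ on $\C^m$ are equal.

Choose a basis $s_0,\dots,s_m$ of $H^0(X,K^d)$. Apply the theorem with $p=2/d$, $\mu=|s_0|^{p}$, $\mu'=|Ts_0|^{p}$, $u_j=s_j/s_0$ and $u_j'=Ts_j/Ts_0$. The supports of the two image measures are the affine parts of the $d$-canonical images of $X$ and $Y$, so these images coincide. Since $d\geq3$, both $d$-canonical maps are embeddings.
\end{proof}

The quadratic differentials recover the marking. This step holds in every rank.

\begin{proposition}\label{marked}
If $\cB_X$ is shared with $Y$, then $X=Y$ in $\T_\Sigma$.
\end{proposition}

\begin{proof}
Let $\gamma$ be an essential simple closed curve. Its extremal length $\Ext_Y(\gamma)$ is the supremum, over conformal metrics on $Y$, of the squared length of the homotopy class divided by the area. We show that $\Ext_X(\gamma)\leq\Ext_Y(\gamma)$. This suffices, because the Teichm\"uller distance from $X$ to $Y$ is $\frac12\log\sup_\gamma\Ext_X(\gamma)/\Ext_Y(\gamma)$ by Kerckhoff's formula \cite{Ker80}.

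Let $\omega$ be a Jenkins--Strebel differential on $X$ with a single horizontal cylinder, of core $\gamma$ and circumference $L$. Then $\Ext_X(\gamma)=L^2/\int|\omega|$; see \cite{Str84}. Put $a=(\omega,0,\dots,0)$. By Lemma \ref{continuation}, the $i$-th component of $\Phi(t\cdot a)$ is a polynomial in $t\in\C$ of degree at most $d_i$. Hence
\[
b=\lim_{t\to\infty}t^{-1}\cdot\Phi(t\cdot a)
\]
exists, and $\cA(b)=\cA(a)$. By \eqref{scaled}, the two opers are gauge equivalent to $\nabla+t\varphi_a+O(1)$ on $X$ and to $\nabla+t\varphi_b+O(1)$ on $Y$. Let $\mu_j(t)$ be the eigenvalues of their common monodromy along $\gamma$, and put
\[
l(t)=\Big(\sum_j\log^2|\mu_j(t)|\Big)^{1/2}.
\]
We write $t=ru$ with $|u|=1$ and let $r\to\infty$.

First we compute on $X$. Take a coordinate on the cylinder with $\omega=dz^2$, real along the core. Parallel sections along the core solve $v'=-(tM+B_t(z))v$. Here $B_t$ is $L$-periodic and uniformly bounded, and $M=\ad(f+e)$ is diagonalizable, say $M=\diag(\lambda_j)$. The unitary substitution $v=\exp(-iz\operatorname{Im}(tM))w$, followed by a rescaling of $z$ by $r$, turns this system into a uniformly $O(1/r)$ perturbation of $w'=-\operatorname{Re}(uM)w$. The Lyapunov exponents of a constant system are continuous under uniformly small perturbations, by the roughness of exponential dichotomies \cite{Cop78}. The exponents of the original system are $L^{-1}\log|\mu_j(t)|$, so
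\begin{equation}\label{lower}
\lim_{r\to\infty}\frac{l(ru)}{r}=L\Big(\sum_j(\operatorname{Re}u\lambda_j)^2\Big)^{1/2}.
\end{equation}
Note also that $\cA(a)=\sum|\lambda_j|^2\int|\omega|$.

Next we estimate on $Y$. Let $h$ be given by Lemma \ref{normal} for $b$ and $\delta$, and let $c$ be a curve homotopic to $\gamma$. In a parallel frame along $c$, the metric $h$ traces a path of length $\int_c|\psi(\dot c)|$ in the symmetric space of Hermitian metrics. The distance between its endpoints is the Euclidean norm of the logarithms of the singular values of the monodromy. By Weyl's inequality, this is at least $l(t)$. Therefore
\begin{equation}\label{upper}
\lim_{r\to\infty}\frac{l(ru)}{r}\leq\int_c\tfrac12\big|u\varphi_b(\dot c)+\bar u\varphi_b(\dot c)^*\big|_h .
\end{equation}
Take $L^2$-norms over the circle $|u|=1$ in \eqref{lower} and \eqref{upper}. Minkowski's inequality gives
\[
L\Big(\sum_j|\lambda_j|^2\Big)^{1/2}\leq\int_c|\varphi_b(\dot c)|_h .
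\]
Now $|\varphi_b|_h$ is a conformal metric on $Y$ of area at most $\cA(a)+\delta$. Hence
\[
\Ext_Y(\gamma)\geq\frac{L^2\sum|\lambda_j|^2}{\cA(a)+\delta},
\]
and the right side tends to $\Ext_X(\gamma)$ as $\delta\to0$.
\end{proof}

\subsection{Generic injectivity}
The pre-symplectic form $\Hol^*\eta$ of \cite{San18} enters through the next lemma.

\begin{lemma}\label{kernel}
If $\ell\geq2$, the directions $H^0(X,K^{d_\ell})\subset\cB_X$ lie in the kernel of $\Hol^*\eta$ at every point $(X,q)$.
\end{lemma}

\begin{proof}
Along any path of opers, the derivative $\dot D$ of \eqref{model} lowers the grading of $V$ by at most one. The form $\alpha=s\ad e_\ell$ raises it by $d_\ell-1\geq2$. Hence $\tr(\alpha\wedge\dot D)=0$ pointwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose a countable base of open sets of $\Op^\pm$, on each of which $\Hol$ is an embedding. The opers which share their holonomy with another oper form the union of the locally closed analytic sets $U\cap\Hol^{-1}(\Hol(U'))$, where $U,U'$ range over disjoint members of the base. We must show that each of these sets has empty interior in $\Op_X$.

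Suppose instead that one of them contains a non-empty connected open set $\Omega\subset\Op_X$. Then $\Hol(\Omega)=\Hol(\Omega')$ for a submanifold $\Omega'\subset U'$ biholomorphic to $\Omega$. If $\Omega'\subset\Op_{\overline\Sigma}$, then $\cP^-$ contains a manifold of dimension $N\geq8(g-1)$, contrary to Theorem \ref{B}. So $\Omega'\subset\Op_\Sigma$.

Let $(Y,q')\in\Omega'$. By Lemma \ref{kernel}, the space $d\Hol(H^0(Y,K^{d_\ell}))$ is $\eta$-orthogonal to the tangent space of $\Hol(\Omega')$. That tangent space is Lagrangian, since $\Hol(\Omega')$ is open in $\cL_X$. Hence $H^0(Y,K^{d_\ell})$ is tangent to $\Omega'$. This holds at every point of $\Omega'$, so $\Omega'$ contains a neighborhood of $q'$ in $q'+H^0(Y,K^{d_\ell})$. This subspace is therefore shared with $X$.

By Proposition \ref{unmarked}, $Y$ lies in the mapping class group orbit of $X$. The orbit is countable and $\Omega'$ is connected, so $Y$ is the same at all points of $\Omega'$. Thus $\cB_X$ is shared with $Y$, and Proposition \ref{marked} gives $Y=X$. Injectivity on $\Op_X$ now gives $\Omega=\Omega'$, which contradicts $U\cap U'=\emptyset$.
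\end{proof}

\subsection{Double points}

\begin{proof}[Proof of Theorem \ref{C}]
If $g\geq3$, let $\sigma$ be a hyperelliptic involution of $\Sigma$. If $g=2$, let $\sigma$ be an orientation-preserving involution which exchanges the two handles and has a torus as quotient. The number of fixed points is $n=2g+2$ in the first case and $n=2$ in the second. In both cases there is an essential simple closed curve $\gamma$ which is not isotopic to $\sigma(\gamma)$.

Choose a $\sigma$-invariant hyperbolic structure $X_0$, and let $\rho_0=\Hol(X_0,0)$. Let $P$ be the projective structure obtained from $X_0$ by $2\pi$-grafting along $\gamma$, and let $X$ be its underlying point of $\T_\Sigma$. Then $\sigma^*P$ is the grafting along $\sigma(\gamma)$, and it lies over $Y=\sigma^*X$. The two structures have the same Fuchsian holonomy. They are distinct, because a grafted Fuchsian structure determines its grafting curve \cite{Gol87}. Holonomy is injective on each fiber, so $X\neq Y$.

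Let $\kappa$ act on $U_i$ by $(-1)^{d_i}$. This is an automorphism of $\g$: it is the involution of \cite[Proposition 6.1]{Hit92}, which negates $f$ and every $e_i$, composed with the automorphism acting by $(-1)^j$ on $\g_j$. It fixes $\mathfrak s$ pointwise and acts on opers by $q_i\mapsto(-1)^{d_i}q_i$. Hence $\iota=\sigma^*\circ\kappa$ is a holomorphic involution of $\cF$ which fixes $\rho_0$ and carries $\cL_X$ to $\cL_Y$. If $F$ is its fixed locus, then
\begin{equation}\label{inclusion}
\rho_0\in\cL_X\cap F\subset\cL_X\cap\cL_Y .
\end{equation}

Near $\rho_0$, the set $F$ is a submanifold tangent to the $(+1)$-eigenspace of $\iota$ on $H^1(\Sigma,V)$, where $V$ is the flat bundle of $(X_0,0)$. At a fixed point, $\sigma$ acts on $K^j$ by $(-1)^j$. The trace of $\iota$ on the fiber of $V$ there is thus
\[
\sum_{i=1}^\ell(-1)^{d_i}\sum_{|j|<d_i}(-1)^j=-\ell .
\]
Since $H^0(\Sigma,V)=H^2(\Sigma,V)=0$, the Lefschetz formula shows that $\iota$ has trace $n\ell$ on the $2N$-dimensional space $H^1(\Sigma,V)$. Therefore $\dim_{\rho_0}F=N+n\ell/2$, and
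\[
\dim_{\rho_0}(\cL_X\cap F)\geq N+(N+n\ell/2)-2N=n\ell/2 .
\]
Together with \eqref{inclusion}, this proves (1).

For the types listed in (2), $\mathfrak s$ is a maximal proper subalgebra of $\g$ \cite{Dyn52}. Let $\Xi$ be the oper induced by $P$. The set $\Hol^{-1}(F)$ has dimension at least $3g-3+n\ell/2$ at $\Xi$. Each of its points near $\Xi$ is distinct from its image under $\sigma^*\circ\kappa$ and has the same holonomy. So it suffices to find such a point whose holonomy is Zariski dense.

The moduli space of flat $\PSL$-bundles immerses in $\cF$ at $\rho_0$, because $\mathfrak s$ is a direct summand of $\g$. By the computation above for $\ell=1$, the projective structures near $P$ which induce points of $\Hol^{-1}(F)$ form a manifold of dimension $3g-3+n/2$. As $\ell\geq2$, there is a sequence $\Xi_m\to\Xi$ in $\Hol^{-1}(F)$ whose terms are not induced by projective structures near $P$.

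Represent their holonomies by homomorphisms $\rho_m\to\rho_0$, and let $\mathfrak m_m$ be the Lie algebra of the Zariski closure of $\rho_m$. It is non-zero for large $m$, since $\rho_0$ has an eigenvalue off the unit circle. A subsequence converges in a Grassmannian to a non-zero subalgebra $\mathfrak m$ normalized by $\rho_0$, and hence by $\mathfrak s$. By maximality, either $\mathfrak m=\mathfrak s$ or $\mathfrak m+\mathfrak s=\g$.

Suppose $\mathfrak m=\mathfrak s$. By the rigidity of semisimple subalgebras \cite{Ric67}, $\mathfrak m_m$ is conjugate to $\mathfrak s$ by elements tending to the identity. The normalizer of $\mathfrak s$ is the principal $\PSL$, so we may assume that $\rho_m$ takes values in it. Then $\rho_m$ is the holonomy of a projective structure tending to $P$. Since $\Hol$ is locally injective, this structure induces $\Xi_m$, a contradiction.

Hence $\mathfrak m+\mathfrak s=\g$. Then $\mathfrak m$ is a non-zero ideal, so $\mathfrak m=\g$, and $\rho_m$ is Zariski dense for large $m$ in the subsequence.
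\end{proof}

\textbf{Remark:} For $\PSL$ and $g\geq3$, the count in (1) can be checked directly. The hyperelliptic quasi-Fuchsian groups form a manifold of dimension $4g-2$ in a space of dimension $6g-6$. The $(3g-3)$-dimensional manifold $\cL_X$ meets it at $\rho_0$, and so meets it in dimension at least $g+1$. Every point of this intersection also lies in $\cL_{\sigma^*X}$.

\begin{thebibliography}{OSWW20}
\bibitem[Bab23]{Bab23} S. Baba, \emph{Bers' simultaneous uniformization and the intersection of Poincar\'e holonomy varieties}, Geom. Funct. Anal. 33 (2023), 1379--1453; arXiv:2103.04499.
\bibitem[Bab25]{Bab25} S. Baba, \emph{Intersection of holonomy varieties of $\mathbb{C}P^1$-structures}, arXiv:2502.11322.
\bibitem[BD05]{BD05} A. Beilinson and V. Drinfeld, \emph{Opers}, arXiv:math/0501398.
\bibitem[Ber60]{Ber60} L. Bers, \emph{Simultaneous uniformization}, Bull. Amer. Math. Soc. 66 (1960).
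\bibitem[Cop78]{Cop78} W. A. Coppel, \emph{Dichotomies in stability theory}, Lecture Notes in Math. 629, Springer, 1978.
\bibitem[DW26]{DW26} P. Dimakis and R. Wentworth, \emph{Discreteness of real $\mathrm{SL}_n$-opers}, arXiv:2610.07453.
\bibitem[Don85]{Don85} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).
\bibitem[Dum17]{Dum17} D. Dumas, \emph{Holonomy limits of complex projective structures}, Adv. Math. 315 (2017).
\bibitem[Dyn52]{Dyn52} E. B. Dynkin, \emph{Semisimple subalgebras of semisimple Lie algebras}, Mat. Sbornik 30 (1952).
\bibitem[EFK23]{EFK23} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023), 2015--2071.
\bibitem[Fal83]{Fal83} G. Faltings, \emph{Real projective structures on Riemann surfaces}, Compositio Math. 48 (1983), 223--269.
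\bibitem[Gol84]{Gol84} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem[Gol87]{Gol87} W. Goldman, \emph{Projective structures with Fuchsian holonomy}, J. Differential Geom. 25 (1987), 297--326.
\bibitem[GR84]{GR84} H. Grauert and R. Remmert, \emph{Coherent analytic sheaves}, Springer, 1984.
\bibitem[Hit92]{Hit92} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).
\bibitem[Ker80]{Ker80} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).
\bibitem[Kos63]{Kos63} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).
\bibitem[KS08]{KS08} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).
\bibitem[Lem26]{Lem26} J. Lema, \emph{Epstein--Poincar\'e surfaces for $G$-opers}, arXiv:2601.09936.
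\bibitem[Mar03]{Mar03} V. Markovic, \emph{Biholomorphic maps between Teichm\"uller spaces}, Duke Math. J. 120 (2003).
\bibitem[OSWW20]{OSWW20} A. Ott, J. Swoboda, R. Wentworth and M. Wolf, \emph{Higgs bundles, harmonic maps, and pleated surfaces}, arXiv:2004.06071.
\bibitem[Ric67]{Ric67} R. W. Richardson, \emph{A rigidity theorem for subalgebras of Lie and associative algebras}, Illinois J. Math. 11 (1967).
\bibitem[Rud76]{Rud76} W. Rudin, \emph{$L^p$-isometries and equimeasurability}, Indiana Univ. Math. J. 25 (1976).
\bibitem[San18]{San18} A. Sanders, \emph{The pre-symplectic geometry of opers and the holonomy map}, arXiv:1804.04716.
\bibitem[Str84]{Str84} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.
\bibitem[Tan97]{Tan97} H. Tanigawa, \emph{Grafting, harmonic maps and projective structures on surfaces}, J. Differential Geom. 47 (1997).
\end{thebibliography}

\end{document}
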